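# The $L^1$ norm of the Möbius and Liouville exponential sums is $x^{1/2+o(1)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture that the exponential sums formed with the Möbius and Liouville functions have $L^1$ norm $x^{1/2+o(1)}$. The best previous exponent valid for all large $x$ was $1/4$. We also classify the multiplicative functions of subpolynomial growth whose $L^1$ norm is $O(x^{1/2-\delta})$ for some $\delta>0$, answering a question of Bazin and Klurman. The main new tool is an inverse theorem for the dilation of sparse subsets of the circle by primes.

## 1. Introduction

Write $e(u)=e^{2\pi iu}$ and
$$S_f(x;\alpha)=\sum_{n\le x}f(n)e(n\alpha),\qquad I_f(x)=\int_0^1|S_f(x;\alpha)|\,d\alpha .$$
Such sums are expected to have no more than square-root cancellation unless $f$ has additive structure. Bazin [B] proved that $\sup_{y\le x}|S_f(y;\alpha)|\gg x^{1/6-\varepsilon}$ for $f=1_{\Omega(n)=k}$ and $k\le(2-\varepsilon)\log\log x$, using the main terms of $S_f$ at rational points. For the Liouville function $\lambda=\sum_k(-1)^k1_{\Omega(n)=k}$ these main terms cancel, and the expected exponent $1/2$ was unknown even on average over $\alpha$.

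The conjecture that $I_\lambda(x)$ and $I_\mu(x)$ are at least $x^{1/2-o(1)}$ is recorded in [PR2, §1] and [BK, §1]. The previous results are as follows.

- Balog and Perelli [BP] obtained the lower bound $x^{c/\log\log x}$.
- Balog and Ruzsa [BR] proved $I_\mu(x)\gg x^{1/6}$.
- Pandey and Radziwiłł [PR1] obtained $x^{1/4-\varepsilon}$ for both functions, and Li, Sun and Wang [LSW] proved $I_\lambda(x)\gg x^{1/4}$.
- Krause, Li, Sun and Wang [KLSW] proved that $I_\lambda(x)\ge x^{1/3-\varepsilon}$ for some arbitrarily large $x$.

We prove the conjecture.

**Theorem 1.** *As $x\to\infty$, we have $I_\lambda(x)=x^{1/2+o(1)}$ and $I_\mu(x)=x^{1/2+o(1)}$.*

By Hölder's inequality, the $s$-th moment of either sum is then $x^{s/2+o(1)}$ for every fixed $0<s\le2$.

Let $\mathcal F$ be the class of multiplicative functions with $f(n)\ll_\varepsilon n^\varepsilon$ for every $\varepsilon>0$. For $f\in\mathcal F$, Parseval's identity gives $I_f(x)\le x^{1/2+o(1)}$.

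**Theorem 2.** *Let $f\in\mathcal F$ satisfy $\sum_{p\le y}f(p)\log p=(z+o(1))y$ with $z\in\mathbb C\setminus\{0,1\}$. Then $I_f(x)=x^{1/2+o(1)}$.*

For $z\ne0,1$ this covers $z^{\omega(n)}$, the divisor functions $\tau_z$, and $z^{\Omega(n)}$ with $|z|\le1$.

**Theorem 3.** *For $f\in\mathcal F$ the following are equivalent.*

1. *$I_f(x)\ll x^{1/2-\delta}$ for some $\delta>0$.*
2. *$\sum_{p\le y}|f(p)-g(p)|\ll y^{1-c}$ for some $c>0$, where either $g(p)=0$ for all $p$, or $g(p)=\chi(p)p^{it}$ for a Dirichlet character $\chi$ and a real $t$.*

Building on [PR2], Bazin and Klurman [BK] treated $1$-bounded completely multiplicative $f$ with $\sum_{n\le x}|f(n)|^2\gg x$. They showed that $I_f(x)\ll x^{\varepsilon_0}$, with $\varepsilon_0$ sufficiently small, implies $\sum_p|f(p)-\chi(p)p^{it}|/p<\infty$ for some $\chi,t$. They asked for the optimal $\varepsilon_0$. Theorem 3 shows that every $\varepsilon_0<1/2$ works, with a stronger conclusion.

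Theorems 2 and 3 use one deep input, the quasi-Riemann hypothesis:

> **(Q)** There is $\theta\in(0,1/4]$ such that no Dirichlet $L$-function vanishes in $\operatorname{Re}s>1-\theta$.

This is proved in [O] with $\theta=1/8$. **Theorem 1 does not depend on [O].** Our argument gives no rate for the $o(1)$, and it does not improve the pointwise bound of [B].

**Method.** We construct a trigonometric polynomial that correlates with $S_f$ and has no large values, apart from an error that is small in $L^2$. It is obtained by applying a signed sum of dilations many times. If one step created large values, some sparse set would nearly attain the spectral bound for dilation by primes. Section 3 shows that such a set must concentrate near the fractions with some common denominator. Near these fractions the step is diagonalised by Dirichlet characters, and we choose its coefficients to be nearly orthogonal to all of them.

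Several ideas come from earlier work. The dichotomy on zeros of $L$-functions is from [PR1], and factorable test functions appear in [KLSW]. Lifting frequencies to larger scales is an idea of Walsh [W], and long walks labelled by primes were used in [MRT]. The central new argument is Step 1 in the proof of Theorem 3.1.

## 2. Preliminaries

The integer $P$ tends to infinity along a sequence, and every object may depend on $P$ unless it is called fixed. Implied constants, and constants denoted by $C$, may depend on fixed quantities.

We write $X\lessapprox Y$ if $X\le P^{o(1)}Y$, uniformly in all running variables, and $X\approx Y$ if $X\lessapprox Y\lessapprox X$. A quantity is *negligible* if it is $O(P^{-c})$ for some fixed $c>0$. A nonnegative quantity that is not negligible is $\gtrapprox1$ along a subsequence.

For a Borel set $E\subset\mathbb T=\mathbb R/\mathbb Z$, let $|E|$ be its measure, $E^r$ its open $r$-neighbourhood, and $[E]_r=|E^r|$. Then $[E]_{Cr}\le C[E]_r$ for $C\ge1$. We write $m^{-1}E=\{\alpha:m\alpha\in E\}$.

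The dilation operators and their adjoints are
$$U_mF(\alpha)=F(m\alpha),\qquad U_m^*F(\alpha)=\frac1m\sum_{j\bmod m}F\Big(\frac{\alpha+j}m\Big).$$
They preserve positivity. For coprime $m,n$,
$$U_m^*U_n=U_nU_m^*,\qquad\text{hence}\qquad \langle U_mF,U_nF\rangle=\langle U_n^*F,U_m^*F\rangle. \tag{1}$$
Put $K=e^5$. Let $\mathcal P=\mathcal P(P)$ be the set of primes in $[P/K,KP]$, and let
$$T=T_P=\sum_{p\in\mathcal P}U_p .$$
For large $P$ we have $\#\mathcal P\le P$. In Sections 2 and 3 the letters $p,p',\ell$ denote elements of $\mathcal P$.

**Lemma 2.1.** *Let $\mathcal S$ be a set of at most $M$ positive integers of size $P^{O(1)}$. Suppose that $F$ has total variation at most $P^{O(1)}$, and that $\|F\|_2+M^{1/2}\|F\|_1\lessapprox N$, where $N\ge P^{-O(1)}$. Then, for any coefficients $|b(m)|\lessapprox1$,*
$$\sum_{m\in\mathcal S}\|U_m^*F\|_2^2\lessapprox N^2,\qquad \Big\|\sum_{m\in\mathcal S}b(m)U_mF\Big\|_2^2\lessapprox MN^2 .$$

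*Proof.* We have $|\hat F(n)|\le P^{O(1)}/|n|$. Splitting at a large fixed power of $P$ and using the divisor bound gives
$$\sum_{n\ne0}\tau(|n|)|\hat F(n)|^2\lessapprox N^2 .$$
The $n$-th Fourier coefficient of $U_m^*F$ is $\hat F(mn)$, so the first bound follows, with the zero frequency contributing at most $M\|F\|_1^2$.

For $n\ne0$, the $n$-th coefficient of the second function is $\sum_{m\in\mathcal S,\,m\mid n}b(m)\hat F(n/m)$. Apply Cauchy–Schwarz and $\tau(mn)\le\tau(m)\tau(n)$. The zero frequency contributes $\lessapprox M^2\|F\|_1^2$. ∎

In particular, if $E$ is a union of arcs of length at least $P^{-O(1)}$ and $|E|\le P^{-2}$, then
$$\sum_p\|U_p^*1_E\|_2^2\lessapprox|E|,\qquad \|T1_E\|_2^2+\|T^*1_E\|_2^2\lessapprox P|E|,\qquad \|TT^*1_E\|_2^2\lessapprox P^2|E|. \tag{2}$$
The last bound is the lemma applied to $F=T^*1_E$.

Now let $E$ be any set with $[E]_r\lessapprox P^{-3}$, where $r\ge P^{-O(1)}$. For $V>0$,
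$$[\{T^*1_E\ge V\}]_{Pr}\lessapprox \frac{P[E]_r}{V^2},\qquad [\{TT^*1_E\ge V\}]_{r}\lessapprox \frac{P^2[E]_r}{V^2}. \tag{3}$$
Indeed, each of these neighbourhoods lies in the corresponding level set for $E^{K^2r}$, so (2) and Chebyshev's inequality apply.

**Lemma 2.2.** *Let $0\le e_i\lessapprox a_i$ for $i$ in a set of size at most $n$. Suppose that $\sum e_i\gtrapprox na$ and $\sum a_i^2\lessapprox na^2$, where $a>0$. Then $\gtrapprox n$ indices satisfy both $e_i\gtrapprox a$ and $a_i\lessapprox a$.*

*Proof.* The indices with $e_i\ge(\sum e_j)/(2n)$ carry at least half of the sum. By Cauchy–Schwarz there are $\gtrapprox n$ of them. By Markov's inequality, half of these have $a_i\lessapprox a$. ∎

## 3. An inverse theorem for dilation by primes

Fix a positive integer $\sigma$, and put $X=P^\sigma$ and $r=1/X$. The *cells* at resolution $r$ are the arcs $[jr,(j+1)r)$. Define
$$\mathcal O(q,\delta)=\bigcup_{(a,q)=1}\Big[\frac aq-\delta,\frac aq+\delta\Big]\subset\mathbb T .$$

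For fixed $d>0$, a *tight pair of exponent $d$* consists of a nonempty union of cells $A$ with $|A|\le P^{-4}$, and a set $B$, such that
$$T1_B\gtrapprox P^d\ \text{ on }A,\qquad [B]_{Pr}\lessapprox P^{2d-1}|A| .$$
Thus the bound for $\|T1_B\|_2$ in (2) is essentially attained on $A$. Necessarily $d\le1$. Replacing $B$ by $B^{Pr}$, we may always assume that (2) applies to $B$.

**Theorem 3.1.** *Let $A_0$ be a union of cells with $|A_0|\le P^{-4}$. Suppose that there is a tight pair $(A,B)$ with $A\subset A_0$. Then, along a subsequence, there are $q\ge1$ and $\delta\ge r$ such that*
$$|A_0\cap\mathcal O(q,\delta)|\gtrapprox q\delta .$$

The following lemma produces tight pairs from averaged information.

**Lemma 3.2.** *Let $D\ge P^\eta$ with $\eta>0$ fixed, and let $Z>0$. Suppose that the cells meeting $E$ have total measure at most $P^{-4}$, and that*
$$\int_ET1_B\gtrapprox Z,\qquad D|E|\lessapprox Z,\qquad [B]_{Pr}\lessapprox DZ/P .$$
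*Then, along a subsequence, there is a tight pair $(A',B')$ of exponent $d'$ such that $P^{d'}\gtrapprox D$ and every cell of $A'$ meets $E$.*

*Proof.* Discard the points of $E$ where $T1_B$ is less than half its average over $E$, and decompose dyadically. This gives $D'\gtrapprox D$ and $E'\subset E$ such that $T1_B\ge D'$ on $E'$ and $D'|E'|\gtrapprox Z$. Hence $[B]_{Pr}\lessapprox D'^2|E'|/P$. Let $A'$ be the union of the cells meeting $E'$, and let $B'=B^{KPr}$. Pass to a subsequence on which $\log D'/\log P$ converges. ∎

We prove Theorem 3.1 in four steps.

### Step 1. There is a tight pair of exponent 1

Consider all tight pairs $(A,B)$ with $A\subset A_0$, defined along any subsequence. The supremum $d$ of their exponents is attained. To see this, take exponents $d_i\to d$, and from the $i$-th subsequence select a sufficiently late term at which both $o(1)$ terms in the definition are at most $1/i$ in size.

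Take a pair of this maximal exponent, put $D=P^d$, and suppose that $d<1$. We will construct another such pair with a much smaller first set.

By (2), $\int(T1_B)^2\lessapprox D^2|A|$. So $T1_B\approx D$ on a set $A^*\subset A$ with $|A^*|\ge|A|/2$. Put
$$A_p=A^*\cap p^{-1}B,\qquad w_p=1_B\sum_{\ell\ne p}U_\ell^*1_{A_p}.$$
Then
$$\sum_p\int w_p=\int_{A^*}T1_B\,(T1_B-1)\approx D^2|A| .$$
The nonzero values of $w_p$ lie in $[1/(KP),P]$. Hence there is $\xi>0$ such that, with $B_p=\{\xi\le w_p<2\xi\}$ and $v_p=w_p1_{B_p}$,
$$\sum_p\int v_p\gtrapprox D^2|A|. \tag{4}$$

**Claim.** $\xi\gtrapprox P/D$.

The function $v=\sum_pv_p$ is supported on $B$, and $v\le T^*(1_{A^*}T1_B)\lessapprox D\,T^*1_{A^*}$. By Cauchy–Schwarz and (4),
$$\sum_p\int_{A^*}Tv_p=\langle T^*1_{A^*},v\rangle\gtrapprox\frac{\|v\|_2^2}{D}\ge\frac{(\int v)^2}{D|B|}\gtrapprox PD|A| .$$
On $A^*$, the nonzero values of $Tv_p$ lie between $\xi$ and $2\xi\,T1_B\lessapprox\xi D$. Another dyadic decomposition gives $V\lessapprox\xi D$ such that
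$$\sum_p\big|\{\alpha\in A^*:Tv_p(\alpha)\ge V\}\big|\gtrapprox D'|A|,\qquad D':=\frac{PD}V\gtrapprox\frac P\xi. \tag{5}$$
We now use the coprimality of distinct primes. By (1),
$$v_p\le\sum_{\ell\ne p}U_\ell^*U_p1_B\le U_pT^*1_B,$$
and so $Tv_p(\alpha)\le(TT^*1_B)(p\alpha)$. Let $B'=\{TT^*1_B\ge V\}$. Then (5) and (3) give
$$\int_AT1_{B'}\gtrapprox D'|A|,\qquad [B']_{Pr}\lessapprox\frac{P^2[B]_{Pr}}{V^2}\lessapprox\frac{D'^2|A|}P .$$
If the claim failed, then $D'\ge P^{d+\varepsilon}$ along a subsequence, for some fixed $\varepsilon>0$. Lemma 3.2 with $Z=D'|A|$ would then contradict the maximality of $d$. This proves the claim.

Now put
$$a=D|A|/P,\qquad a_p=|A^r\cap p^{-1}B^{KPr}|\ge[A_p]_r,\qquad e_p=\int_{A_p}T1_{B_p}.$$
By Cauchy–Schwarz and (2),
$$\sum_pa_p^2\le|B^{KPr}|\sum_p\|U_p^*1_{A^r}\|_2^2\lessapprox Pa^2 .$$
Since $B_p\subset B$, we have $e_p\lessapprox Da_p$. Since $e_p\ge\int v_p$, we have $\sum e_p\gtrapprox PDa$. Lemma 2.2, applied to the numbers $e_p/D$, gives a prime $p$ with $e_p\gtrapprox Da$ and $a_p\lessapprox a$. Moreover $B_p\subset\{T^*1_{A_p}\ge\xi\}$, so (3) and the claim give
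$$[B_p]_{Pr}\lessapprox Pa/\xi^2\lessapprox D^2a/P .$$

Apply Lemma 3.2 to $A_p$ and $B_p$, with $Z=Da$. We obtain a tight pair whose first set lies in $A$ and has measure at most $[A_p]_r\lessapprox P^{d-1}|A|$. Its exponent is at least $d$, and hence equals $d$.

The construction can therefore be repeated. After a fixed number of repetitions exceeding $\sigma/(1-d)$, we have a nonempty union of cells of measure less than $r$. This is impossible, so $d=1$.

### Step 2. Refining the resolution

Let $(A,B)$ be tight of exponent $1$. For $p\ne p'$ put
$$E_{p,p'}=p^{-1}A\cap p'^{-1}A,\qquad B_{p,p'}=p^{-1}B\cap p'^{-1}B,$$
$$a_{p,p'}=|p^{-1}A^{Kr}\cap p'^{-1}A^{Kr}|\ge[E_{p,p'}]_{r/P},\qquad e_{p,p'}=\int_{E_{p,p'}}T1_{B_{p,p'}}\le Pa_{p,p'} .$$
By (1), $a_{p,p'}\le\|U_p^*1_{A^{Kr}}\|_2\|U_{p'}^*1_{A^{Kr}}\|_2$. So (2) gives
$$\sum_{p\ne p'}a_{p,p'}^2\lessapprox|A|^2,\qquad \sum_{p\ne p'}[B_{p,p'}]_r\le\|T1_{B^{KPr}}\|_2^2\lessapprox P^2|A|. \tag{6}$$
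Write $A_\ell=A\cap\ell^{-1}B$. Using (1) again,
$$\sum_{p\ne p'}e_{p,p'}=\sum_\ell\sum_{p\ne p'}\langle U_p1_{A_\ell},U_{p'}1_{A_\ell}\rangle=\sum_\ell\|T^*1_{A_\ell}\|_2^2-\sum_{\ell,p}\|U_p^*1_{A_\ell}\|_2^2 .$$
The subtracted sum is $\lessapprox P|A|$, by (2) and $A_\ell\subset A$. The other sum is $\gtrapprox P^2|A|$ by Cauchy–Schwarz, because $|B|\lessapprox P|A|$ and
$$\sum_\ell\int_BT^*1_{A_\ell}=\int_A(T1_B)^2\gtrapprox P^2|A| .$$

Apply Lemma 2.2 to the numbers $e_{p,p'}/P$, with $n=P^2$ and $a=|A|/P$. It gives $\gtrapprox P^2$ pairs with $e_{p,p'}\gtrapprox|A|$ and $a_{p,p'}\lessapprox|A|/P$. By (6), one of them also has $[B_{p,p'}]_r\lessapprox|A|$.

Now use Lemma 3.2 at resolution $r/P$, with $D=P$ and $Z=|A|$. We obtain a tight pair of exponent $1$ at that resolution. Its first set has measure $\lessapprox|A|/P$ and is mapped into $A^{Kr}$ by multiplication by $p$.

Performing this operation $4\sigma$ times gives a tight pair $(A',B')$ of exponent $1$ at resolution $r'=X^{-5}$, and an integer $m_0\asymp X^4$, such that
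$$A'\text{ consists of }N\lessapprox XP^{-4}\text{ cells},\qquad m_0A'\subset A_0^{Cr}. \tag{7}$$

### Step 3. Finding a denominator

We form a bipartite multigraph. Its left vertices are the $N$ cells $I$ of $A'$. Its right vertices are the cells $J$ at resolution $Pr'$ that meet $B'$, of which there are $\lessapprox N$. Write $A'_p=A'\cap p^{-1}B'$. Whenever $J$ meets $pA'_p$, choose one $I$ with $pI\cap J\ne\emptyset$, and join it to $J$ by an edge labelled $p$.

By Cauchy–Schwarz and (2),
$$P|A'|\lessapprox\sum_p|A'_p|\le\sum_p\int_{pA'_p}U_p^*1_{A'}\lessapprox\Big(|A'|\sum_p|pA'_p|\Big)^{1/2}.$$
So there are $\gtrapprox PN$ edges. Each label occurs $O(1)$ times at each vertex. Successively deleting vertices of small degree leaves a nonempty subgraph in which every vertex sees $\gtrapprox P$ distinct labels. We work in this subgraph.

Let $\alpha_I$ be the midpoint of $I$. Consider a walk from a left vertex $I_0$ to a left vertex $I$, with labels $p_1,p_1',\dots,p_\sigma,p'_\sigma$. Consecutive left vertices satisfy $p_i\alpha_{I_{i-1}}\equiv p_i'\alpha_{I_i}+O(Pr')\pmod 1$. Therefore
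$$m\alpha_{I_0}\equiv m'\alpha_I+O(Xr')\pmod1,\qquad m=\prod p_i\asymp X,\quad m'=\prod p_i'\asymp X. \tag{8}$$
From any $I_0$, such walks realise $\gtrapprox X^2$ pairs $(m,m')$, even if boundedly many labels are forbidden. Fix a value of $m'$ that occurs with $\gtrapprox X$ values of $m$, and choose one end cell for each of these $m$.

By (7), some end cell is chosen $\gtrapprox P^4$ times. Two of its values of $m$ differ by some $h$ with $0<h\le X$, and (8) gives $\|h\alpha_{I_0}\|\ll Xr'$. Thus every left vertex has a representation
$$\alpha_I=a_I/q_I+\beta_I,\qquad (a_I,q_I)=1,\quad q_I\le X,\quad\beta_I\ll Xr' .$$

Now choose $I_0$ with the largest denominator, and write $\alpha_{I_0}=a/q+\beta$. Repeat the construction, forbidding the $O(1)$ labels that divide $q$. By (8), the fractions $ma/q$ and $m'a_I/q_I$ differ by $O(X^{-3})$ modulo $1$. Since $qq_I\le X^2$, they are equal modulo $1$. As $(ma,q)=1$, this forces $q\mid q_I$, so $q_I=q$. Consequently
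$$ma\equiv m'a_I\pmod q,\qquad m\beta=m'\beta_I+O(Xr').$$

Put $\delta=|\beta|+r'$. Every end cell lies in $\mathcal O(q,C\delta)$. A given end cell determines $m$ modulo $q$ and confines it to an interval of length $O(Xr'/\delta)$. It is therefore chosen $O(1+Xr'/(q\delta))$ times. Since some cell is chosen $\gtrapprox P^4$ times, the second term dominates. Hence there are $\gtrapprox q\delta/r'$ distinct end cells, and
$$|A'\cap\mathcal O(q,C\delta)|\gtrapprox q\delta. \tag{9}$$

### Step 4. Returning to $A_0$

Put $q_1=q/(q,m_0)$ and $\delta_1=Cm_0\delta\gg r$. Multiplication by $m_0$ maps $\mathcal O(q,C\delta)$ into $\mathcal O(q_1,\delta_1)$. It expands lengths by $m_0$, and on this set it has multiplicity at most $(q/q_1)(1+2q_1\delta_1)$. By (7) and (9),
$$|A_0^{Cr}\cap\mathcal O(q_1,\delta_1)|\gtrapprox\frac{q_1\delta_1}{1+2q_1\delta_1}.$$
The left side is $O(P^{-4})$, so $q_1\delta_1\le1$. The cells of $A_0$ within distance $Cr$ of $\mathcal O(q_1,\delta_1)$ therefore have total measure $\gtrapprox q_1\delta_1$. They lie in $\mathcal O(q_1,\delta_2)$, where $\delta_2=\delta_1+(C+1)r\asymp\delta_1$. This proves Theorem 3.1. ∎

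**Corollary 3.3.** *Let $A_0$ be a union of cells with $|A_0|\le P^{-4}$, such that $|A_0\cap\mathcal O(q,\delta)|\le P^{-1/2}q\delta$ for all $q\ge1$ and $\delta\ge r$. Let $0\le H\le L$, where $1\le L\le P^{O(1)}$. Suppose that $\|H\|_2\lessapprox1$ and that $H$ has Lipschitz constant at most $P^{-4}/r$. Then, for every fixed $\eta>0$, the quantity*
$$\frac1P\int_{A_0\cap\{TH\ge P^\eta L\}}(TH)^2$$
*is negligible.*

*Proof.* Values of $H$ below $2P^{-2}$ contribute $o(1)$ to $TH$. For dyadic $h\in[P^{-2},L]$ put $B_h=\{h\le H<2h\}$. Since $H\ge h/2$ on $B_h^{Pr}$, we have $[B_h]_{Pr}\lessapprox h^{-2}$.

Suppose that the conclusion fails. Along a subsequence, dyadic decomposition gives $h$, $D$ and $E\subset A_0$ with
$$T1_{B_h}\ge D\text{ on }E,\qquad hD\gtrapprox P^\eta L,\qquad h^2D^2|E|\gtrapprox P .$$
Then $D\gtrapprox P^\eta$ and $[B_h]_{Pr}\lessapprox D^2|E|/P$. Lemma 3.2 with $Z=D|E|$ gives a tight pair whose first set lies in $A_0$. Theorem 3.1 now contradicts the hypothesis on $A_0$. ∎

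## 4. Test functions without large values

A *twist* is a function $\psi(n)=\chi(n)n^{it}$, where $\chi$ is a Dirichlet character modulo $q$ and $t$ is real. Its *height* is $\max(q,|t|)$.

Call a sequence $b$ *admissible* if it has the following properties.

- It is supported on $\mathcal P(P^2)\cup\{p_1p_2:p_1,p_2\in\mathcal P(P)\}$, and $|b|\lessapprox1$.
- For some fixed $\kappa\in(0,1)$ and all twists $\psi$ of height at most $P^{\log P}$,
$$\Big|\sum_mb(m)\psi(m)m^{-1/2}\Big|\le P^{1-\kappa}. \tag{10}$$

**Theorem 4.1.** *Let $b$ be admissible, let $k\ge1$ be fixed, and put*
$$G_k(\alpha)=P^{-k}\sum_{m_1,\dots,m_k}b(m_1)\cdots b(m_k)\,e(m_1\cdots m_k\alpha).$$
*Then $\int_{|G_k|>P^5}|G_k|^2$ is negligible.*

The point is that the exponent $5$ does not depend on $k$.

*Proof.* Let $\mathcal T=P^{-1}\sum b(m)U_m$ and $G_0(\alpha)=e(\alpha)$, so that $G_{j+1}=\mathcal TG_j$. Parseval's identity and the divisor bound give $\|G_j\|_2\lessapprox1$. We prove by induction on $j\le k$ that the integral of $|G_j|^2$ over $\{|G_j|>P^{4+j/k}\}$ is negligible. The case $j=0$ is trivial. Assume it for some $j<k$, and put $G=G_j$, $V=P^{4+j/k}$ and $\eta=1/(2k)$.

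**Truncation.** Let $\Pi_V$ be the radial projection of $\mathbb C$ onto the disc $|z|\le V$, which is $1$-Lipschitz. Write $G=G^-+F+G^+$, where
$$G^-=\Pi_{V/P}G,\qquad F=\Pi_VG-\Pi_{V/P}G,\qquad G^+=G-\Pi_VG .$$
Trivially $|\mathcal TG^-|\lessapprox V$. The norm $\|G^+\|_2$ is negligible and $\|G^+\|_1\lessapprox1/V$, so $\|\mathcal TG^+\|_2$ is negligible by Lemma 2.1. Also
$$\|F\|_\infty\le V,\qquad \|F\|_2\lessapprox1,\qquad\|F\|_1\lessapprox P/V\le P^{-3},$$
so $\|\mathcal TF\|_2\lessapprox1$.

Fix an even $\sigma$ so large that $r=P^{-\sigma}$ satisfies $V+\operatorname{Lip}(F)\le P^{-10}/r$. Let $A$ be the union of the cells meeting $\{|\mathcal TF|\ge2P^\eta V\}$. Then
$$|\mathcal TF|\ge P^\eta V\text{ on }A,\qquad |A|\le V^{-2}\le P^{-8}. \tag{11}$$
Wherever $|\mathcal TG|>P^{2\eta}V$, one of $|\mathcal TF|$ and $|\mathcal TG^+|$ is at least $|\mathcal TG|/3$. It therefore suffices to show that $\int_A|\mathcal TF|^2$ is negligible.

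**Decomposition of $A$.** Call $(q,\delta)$ *heavy* if $\delta\ge r$ and $|A\cap\mathcal O(q,\delta)|\ge q\delta/P$. This implies $q\delta\le P^{-7}$ and $q\le1/r$. For each $q$ occurring in a heavy pair, let $\delta_q$ be the largest corresponding $\delta$. Sums over $q$ below run over these $q$. Put $\Sigma=\sum_qq\delta_q$.

We use the classical overlap estimate [DS]
$$|\mathcal O(q,\delta)\cap\mathcal O(q',\delta')|\le8qq'\delta\delta'\qquad(q\ne q').$$
To verify it, note that the centres of two intersecting arcs differ by $c/\operatorname{lcm}(q,q')$, where $0<|c|\le(\delta+\delta')\operatorname{lcm}(q,q')$. Each $c$ arises from at most $\gcd(q,q')$ pairs of arcs, and each pair contributes at most $2\min(\delta,\delta')$.

For $R\ge1$, the function $N_R=\sum_q1_{\mathcal O(q,R\delta_q)}$ thus satisfies $\int N_R(N_R-1)\le8R^2\Sigma^2$. Taking $R=1$ gives
$$\Sigma/P\le\int_AN_1\le|A|+\sqrt{8|A|}\,\Sigma ,$$
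so $\Sigma\ll P|A|\le P/V^2$. From now on take $R=4K^2P^2$. Since $N_R\le1+N_R(N_R-1)$,
$$\int N_R|F|^2\le\|F\|_2^2+8V^2R^2\Sigma^2\lessapprox1+P^6/V^2\lessapprox1. \tag{12}$$
Let $A_1$ be the union of the cells of $A$ that meet some $\mathcal O(q,\delta_q)$, and let $A_0=A\setminus A_1$.

**The integral over $A_0$.** By construction, $|A_0\cap\mathcal O(q,\delta)|\le q\delta/P$ for every $q\ge1$ and $\delta\ge r$. Together with (11), this shows that $A_0$ satisfies the hypotheses of Corollary 3.3 both for $P$ and for $P^2$.

Put $H=P^{-1/2}T_P|F|$. Then $H\le P^{1/2}V$, and $\|H\|_2\lessapprox1$ by Lemma 2.1. The functions $|F|$ and $H$ satisfy the required Lipschitz bounds. By the support of $b$, on $A_0$ we have
$$P^\eta V\le|\mathcal TF|\lessapprox P^{-1}T_{P^2}|F|+P^{-1/2}T_PH .$$
Where the first term on the right is the larger, apply the corollary to $|F|$, with parameter $P^2$ and $L=V$. Elsewhere, apply it to $H$, with parameter $P$ and $L=P^{1/2}V$. It follows that $\int_{A_0}|\mathcal TF|^2$ is negligible.

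**The integral over $A_1$.** This set is covered by the sets $\mathcal O(q,2\delta_q)$. Let $\mathcal T_q$ be the part of $\mathcal T$ with $(m,q)=1$. Since $q$ has $O(1)$ prime factors of size at least $P/K$, only $O(P)$ terms are omitted. So $|\mathcal TF-\mathcal T_qF|\lessapprox V$, and (11) gives $|\mathcal TF|\le2|\mathcal T_qF|$ on $A$.

For either choice of sign, define the following functions on $(\mathbb Z/q\mathbb Z)^\times\times\mathbb R$:
$$\Phi(a,u)=e^{u/2}F(a/q\pm e^u)\,1_{e^u\le R\delta_q},$$
$$\Psi(a,u)=\frac1P\sum_{(m,q)=1}\frac{b(m)}{\sqrt m}\cdot\frac1r\int_0^r\Phi(ma,u+\log m+s)\,ds .$$
For $e^u\le2\delta_q$ the cutoff in each term of $\Psi$ equals $1$, and our choice of $r$ gives
$$\Psi(a,u)=e^{u/2}\big(\mathcal T_qF(a/q\pm e^u)+O(1)\big).$$
The map $\Phi\mapsto\Psi$ is a convolution on this group, with Fourier multiplier
$$\frac1P\sum_mb(m)\chi(m)m^{-1/2+it}\cdot\frac1r\int_0^re^{ist}\,ds .$$
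By (10), the multiplier has modulus at most $P^{-\kappa}$ for $|t|\le P^{\log P}$. The same holds for larger $|t|$, because the last factor is $O(1/(r|t|))$. The arcs of $\mathcal O(q,R\delta_q)$ are disjoint, so Plancherel's theorem gives
$$\int_{\mathcal O(q,2\delta_q)}|\mathcal T_qF|^2\ll P^{-2\kappa}\int_{\mathcal O(q,R\delta_q)}|F|^2+q\delta_q .$$
Summing over $q$ and using (12), we obtain $\int_{A_1}|\mathcal TF|^2\lessapprox P^{-2\kappa}+\Sigma$. This is negligible, and the induction is complete. ∎

## 5. Proofs of Theorems 1 and 2

Fix $f\in\mathcal F$ and an integer $k\ge1$.

**Lemma 5.1.** *Suppose that $(KP)^{2k}\le x\ll P^{2k}$ and $I_f(x)\le x^{1/2-3/k}$. Then $P^{-2}\sum_m b(m)f(m)$ is negligible for every admissible $b$.*

*Proof.* All frequencies of $G_k$ are at most $x$. Only $O(P^{2k-1})$ tuples $(m_1,\dots,m_k)$ from the support of $b$ fail to be pairwise coprime. Hence
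$$\int_0^1S_f(x;\alpha)G_k(-\alpha)\,d\alpha=P^{-k}\Big(\sum_mb(m)f(m)\Big)^k+O(P^{k-1+o(1)}).$$
By Theorem 4.1, the left side is $\ll P^5I_f(x)+P^{-c}\|S_f\|_2\lessapprox P^{k-1}+P^{k-c}$ for some fixed $c>0$. ∎

We now construct admissible sequences. Fix a smooth $W\ge0$ supported in $[0,1]$, put $\tilde W(s)=\int W(u)e^{su}\,du$, and normalise so that $\tilde W(1)=1$. From here on, $p$ and $\ell$ range over all primes. Define
$$\omega_Y(p)=e^{-Y}W(\log p-Y)\log p,\qquad M_\psi(Y)=\sum_p\omega_Y(p)f(p)\overline{\psi(p)},$$
and let $\omega_Y$ vanish off the primes. Under (Q), the explicit formula gives
$$\sum_p\omega_Y(p)\chi(p)p^s=1_{\chi\text{ principal}}\,e^{sY}\tilde W(1+s)+O\big(e^{(\operatorname{Re}s-\theta)Y}\log(q(2+|s|))\big), \tag{13}$$
uniformly for $\chi$ modulo $q$, $Y\ge1$ and $-1/2\le\operatorname{Re}s\le0$.

**Proposition 5.2.** *Assume (Q). There is $c>0$ with the following property. Let $Y$ be large, and suppose that $I_f(x)\le x^{1/2-3/k}$ at $x=(Ke^Y)^{2k}$. Then every twist $\psi$ of height at most $\exp(Y^3)$ satisfies*
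$$\sum_{|\log p-Y|\le3}\big|f(p)M_\psi(Y)-\psi(p)M_\psi(Y+\log p)\big|\le e^{(1-c)Y}. \tag{14}$$

*Proof.* Otherwise there is a sequence of such pairs $(Y,\psi)$, with $Y\to\infty$, along which the left side is $\gtrapprox P:=\lfloor e^Y\rfloor$. For coefficients $|a(p)|\le1$ supported on $|\log p-Y|\le3$, define
$$b(n)=e^Y\sum_pa(p)\Big(\sum_{\ell:\,p\ell=n}\omega_Y(\ell)\overline{\psi(\ell)}-\psi(p)\,\omega_{Y+\log p}(n)\overline{\psi(n)}\Big).$$
This has the support required for admissibility, and $b(n)\ll Y$.

To check (10), write $\psi(n)=\chi(n)n^{it}$ and test $b$ against $\chi'(n)n^{-1/2+it'}$. Apply (13) to both terms, with the character $\chi'\bar\chi$ and $s=-1/2+i(t'-t)$. The error terms total $\lessapprox P^{1-\theta}$. Main terms occur only when $\chi'\bar\chi$ is principal, and they then total
$$e^{(1+s)Y}\tilde W(1+s)\sum_pa(p)p^{-1/2+it'}\big(\chi'(p)-\chi(p)\big).$$
Only primes dividing one of the two moduli contribute, so this is $O(Y^3)$. Thus $b$ is admissible.

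On the other hand,
$$\sum_nb(n)f(n)=e^Y\sum_pa(p)\big(f(p)M_\psi(Y)-\psi(p)M_\psi(Y+\log p)\big)+O(P^{1+o(1)}),$$
where the error accounts for the terms $\ell=p$. A suitable choice of the phases $a(p)$ makes this $\gtrapprox P^2$ in modulus, contradicting Lemma 5.1. ∎

**Proof of Theorem 2.** Partial summation gives $M_1(Y)\to z$. Suppose that for some $k$ we have $I_f(x)\le x^{1/2-3/k}$ for arbitrarily large $x$. Apply (14) with $\psi=1$ at the corresponding values of $Y$. Since $\omega_Y(p)\ll Ye^{-Y}$, it gives
$$M_1(Y)^2-\sum_p\omega_Y(p)M_1(Y+\log p)\ll Ye^{-cY}.$$
The left side tends to $z^2-z\ne0$, a contradiction. As $k$ is arbitrary, the theorem follows. ∎

To make Theorem 1 independent of (Q), we use a result of Pandey and Radziwiłł [PR1]. Their proof is written for $\lambda$, so we include a version of it that covers both functions.

**Lemma 5.3.** *Let $f\in\{\lambda,\mu\}$, and let $\chi$ be a fixed primitive character. If $L(\rho,\chi)=0$ with $\beta=\operatorname{Re}\rho>1/2$, then $I_f(x)\gg_{\chi,\rho,\varepsilon}x^{\beta/2-\varepsilon}$ for every $\varepsilon>0$.*

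*Proof.* Put $w(u)=0$ for $u\le0$, and
$$w(u)=\frac1{2\pi i}\int_{(2)}\frac{(s-1)L(s,\chi)}{s-\rho}\,e^{s^2}u^{-s}\,ds\qquad(u>0).$$
The integrand is entire, so shifting the contour in either direction shows that $w$ is a Schwartz function.

Let $c_p(n)=\sum_{a=1}^{p-1}e(an/p)=p1_{p\mid n}-1$. Then $\sum_nf(n)\chi(n)c_p(n)n^{-s}=R_p(s)/L(s,\chi)$, where
$$R_p(s)=-L(2s,\chi^2)\big(\chi(p)p^{1-s}+1\big)\quad(f=\lambda),\qquad R_p(s)=-\frac{\chi(p)p^{1-s}}{1-\chi(p)p^{-s}}-1\quad(f=\mu).$$
Let $y=x^{1-\varepsilon}$ and $\sqrt y/2\le p\le\sqrt y$. Use Mellin inversion and move the contour to a fixed line in $1/2<\operatorname{Re}s<\beta$. The residue at $\rho$ dominates, giving
$$\Big|\sum_nf(n)\chi(n)c_p(n)w(n/y)\Big|\gg y^\beta p^{1-\beta}.$$
So, for suitable unimodular $\epsilon_p$, the sequence $h(n)=\chi(n)w(n/y)\sum_p\epsilon_pc_p(n)$ satisfies
$$\Big|\sum_{n\le x}f(n)h(n)\Big|\gg y^{1+\beta/2}/\log y ,$$
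since the terms $n>x$ contribute $O(1)$.

The fractions $a/p$ are $1/y$-separated, and $\chi$ is a fixed linear combination of additive characters. Poisson summation therefore gives $\sum_nh(n)e(n\alpha)\ll y$ uniformly in $\alpha$. Hence $I_f(x)\gg y^{\beta/2}/\log y$. ∎

**Proof of Theorem 1.** If (Q) holds, apply Theorem 2 with $z=-1$. If it fails, then for each $\varepsilon>0$ some primitive Dirichlet $L$-function has a zero with real part greater than $1-\varepsilon$. Lemma 5.3 then gives $I_f(x)\gg_\varepsilon x^{1/2-2\varepsilon}$ for $f=\lambda,\mu$. ∎

## 6. Proof of Theorem 3

### Statement 2 implies statement 1

Extend $g$ to a completely multiplicative function. Partial summation gives $I_g(y)\ll\log^2(2y)$. Write $f=g*h$. Then $h\in\mathcal F$ and $h(p)=f(p)-g(p)$. After decreasing $c$, the Euler product shows that $\sum_d|h(d)|d^{c-1}<\infty$.

In the identity $S_f(x;\alpha)=\sum_{d\le x}h(d)S_g(x/d;d\alpha)$, the terms $d\le\sqrt x$ have total $L^1$ norm $O(x^{(1-c)/2}\log^2x)$. The remaining terms form a trigonometric polynomial whose coefficients are $O(x^\varepsilon)$ and have absolute sum $O(x^{1-c/2})$. Its $L^2$ norm is therefore $O(x^{1/2-c/4+\varepsilon})$.

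### Statement 1 implies statement 2

Fix $k>3/\delta$, so that Lemma 5.1 and (14) apply at all large scales. We may assume that statement 2 fails for $g=0$.

**Finding a twist.** By this assumption and Cauchy–Schwarz, there is a sequence $Y_0\to\infty$ with
$$\sum_p\omega_{Y_0}(p)|f(p)|^2\ge e^{-o(Y_0)} .$$
Put $P=\lfloor e^{Y_0}\rfloor$ and $a(p)=(pP)^{1/2}\omega_{Y_0}(p)\overline{f(p)}$, and let $b=a*a$. Then $|\sum b(n)f(n)|\gtrapprox P^2$. By Lemma 5.1, $b$ is not admissible along any subsequence. Since
$$\sum_nb(n)\psi(n)n^{-1/2}=P\,\overline{M_\psi(Y_0)}^{\,2},$$
there are twists $\psi$ of height at most $\exp(Y_0^2)$ with $|M_\psi(Y_0)|\ge e^{-o(Y_0)}$. Write $M=M_\psi$. For these twists, (14) holds for all $Y\ge Y_0/3$.

**A functional equation.** Both $M(Y)$ and its derivative are bounded by $e^{o(Y)}$, uniformly in $\psi$. For $|Y'-Y|\le2$, sum the differences in (14) against $\omega_{Y'}(p)\overline{\psi(p)}$. The prime number theorem, with the power saving supplied by (Q), gives
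$$M(Y)M(Y')=\int W(u)e^uM(Y+Y'+u)\,du+O(e^{-cY}),$$
after decreasing $c$. The integral depends only on $Y+Y'$. With $\varepsilon=c/10$, we deduce that
$$M(Y+h)M(Y+h')=M(Y)M(Y+h+h')+O(e^{-10\varepsilon Y}) \tag{15}$$
for $|h|,|h'|\le1$ and $Y\ge Y_0/2$. The constants are independent of $Y_0$ and $\psi$.

**Propagation to all larger scales.** Starting from $Y=Y_0$, replace $Y$ by $Y-1$ as long as $|M(Y-1)|>e^\varepsilon|M(Y)|$. The upper bound for $M$ forces this to stop after $o(Y_0)$ steps, at a point $Y_1$ where
$$|M(Y_1)|\ge e^{-\varepsilon Y_1},\qquad |M(Y_1)|\ge e^{-\varepsilon}|M(Y_1-1)| .$$
Now fix one sufficiently large $Y_0$, together with its $\psi$ and $Y_1$. Let $Y$ run through $Y_1,Y_1+1,\dots$. Whenever $|M(Y)|\ge e^{-2\varepsilon Y}$, equation (15) with $h=1$ and $h'=-1$ shows that $M(Y\pm1)\ne0$ and
$$\frac{M(Y+1)}{M(Y)}=\frac{M(Y)}{M(Y-1)}\big(1+O(e^{-6\varepsilon Y})\big).$$
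The product of all the error factors is close to $1$, because $Y_1$ is large. By induction, all these ratios have modulus at least $e^{-2\varepsilon}$, and $|M(Y)|\ge e^{-2\varepsilon Y}$ throughout the progression.

**Solving the equation.** For $Y$ in the progression and $0\le h\le1$, equation (15) with $h'=1$ gives
$$\frac{M(Y+1+h)}{M(Y+1)}=\frac{M(Y+h)}{M(Y)}+O(e^{-6\varepsilon Y}).$$
Hence $M(Y+h)/M(Y)=\varrho(h)+O(e^{-6\varepsilon Y})$ for a continuous function $\varrho$ on $[0,1]$ with $\varrho(0)=1$. By (15), $\varrho(h)\varrho(h')=\varrho(h+h')$ whenever $h+h'\le1$. So $\varrho(h)=e^{sh}$ for some $s\in\mathbb C$.

It follows that, for some $z\ne0$ and all large real $Y$,
$$M(Y)=ze^{sY}\big(1+O(e^{-6\varepsilon Y})\big),\qquad -2\varepsilon\le\operatorname{Re}s\le0 .$$
Dividing (14) by $|M(Y)|$ and summing over scales, we obtain
$$\sum_{p\le y}|f(p)-\psi(p)p^s|\ll y^{1-6\varepsilon}.$$
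If $\operatorname{Re}s<0$, this gives statement 2 with $g=0$, which we excluded. So $s$ is purely imaginary, and statement 2 holds with $g(p)=\psi(p)p^s$. ∎
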